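# Capillary-gravity water waves with arbitrary contact angles in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness for irrotational capillary-gravity water waves in a smooth container, with moving contact points in two dimensions or a moving contact line in three dimensions. The contact angle may take any value in $(0,\pi)$. Earlier results were two-dimensional and required acute angles.

## 1. Introduction

Let $n\in\{2,3\}$, and let $\mathcal C\subset\mathbb R^n$ be an open set with smooth boundary, called the wall. The fluid occupies a bounded connected region $\Omega_t\subset\mathcal C$. Its free surface $\Gamma_t$ is compact and embedded, and meets the wall along $\partial\Gamma_t$ at an angle $\omega$ measured through the fluid. The velocity is $u=\nabla\Phi$. Euler's equation holds with pressure $P=-\Phi_t-\frac12|u|^2-gz$, where $z$ is the height. We study

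$$
\begin{cases}
\Delta\Phi=0\ \text{in }\Omega_t,\qquad \partial_\nu\Phi=0\ \text{on the wall},\\
\Gamma_t\text{ has normal speed }\partial_\nu\Phi,\qquad P=\sigma\kappa\ \text{on }\Gamma_t,\\
\beta V_c=\sigma(\cos\omega_s-\cos\omega)\ \text{on }\partial\Gamma_t .
\end{cases}\tag{WW}
$$

Here $\sigma>0$, $\beta\ge0$, $\kappa=\operatorname{div}_{\Gamma_t}\nu$, and $\omega_s$ is Young's angle. The quantity $V_c$ is the speed at which $\partial\Gamma_t$ advances along the wall, normally to itself. The last condition is the law of Ren and E [RE]. For $\beta=0$ it is Young's law.

**Previous results.** For $n=2$, $\beta>0$ and a wall that is straight near the contact points, Ming and Wang proved local well-posedness for $\omega<\pi/16$ [MW1, MW2] and then for $\omega<\pi/2$ [MW3]. Huang, Li and Wang [HLW] treated compressible flows with vorticity, again for $n=2$ and $\omega<\pi/2$. Without surface tension, there is a Cauchy theory for right angles at vertical walls [ABZ], and there are a priori estimates for small angles in any dimension [dP]. For viscous fluids with a three-dimensional contact line, Guo, Tice and Yang [GTY] proved a priori estimates near equilibrium. I know of no well-posedness theorem for (WW) with obtuse angles, or in three dimensions for general acute angles.

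**What is new.** Theorem 1 gives existence, uniqueness and continuous dependence, with no smallness assumption. It improves [MW3] as follows.

1. All contact angles in $(0,\pi)$ are allowed.
2. It holds in three dimensions, where the angle may vary along the contact line.
3. The wall may be curved, and $\beta=0$ is allowed.
4. For $n=2$ it needs one time derivative fewer. The lower-order energy of [MW3] suffices, with compatibility conditions of orders $0,1$ instead of $0,\dots,3$ (Section 7).

As in [MW3], the flow is irrotational, and continuous dependence is proved below the top norm.

**Method.** Near the corner the potential behaves like $r^{\pi/\omega}$. For obtuse angles one therefore cannot expect the bound $\nabla u\in L^\infty$ on which [MW3] relies. We avoid material derivatives. We differentiate a weak Hamiltonian formulation in time, on a fixed domain, and use the Hessian of the Hamiltonian as the energy. Surface tension makes transport a compact perturbation in this energy, so $H^2$ regularity of the potential suffices when $n=2$. When $n=3$, the linearized friction law contains a derivative along the contact line that the energy does not control. We absorb it with a second multiplier.

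The variational structure goes back to Luke [Lu] and Zakharov [Z]. Combining time derivatives with elliptic estimates is classical [DH], and was used for viscous contact points in [GT]. Hessian energies for capillary waves without corners appear in [RT]. The test functions $(\zeta,B\zeta)$ below are a form of Alinhac's good unknown; see [La]. A vector field along the contact line is also used in [GTY].

## 2. Formulation and main theorem

### Coordinates

Suppose $\Gamma_0$ is $C^1$ and $0<\omega<\pi$ on $\partial\Gamma_0$. This means exactly that $\Gamma_0$ is transversal to the wall. A partition of unity then gives a smooth vector field near $\Gamma_0$ that is tangent to the wall, transversal to $\Gamma_0$, and points out of the fluid.

Choose a smooth cross-section $\Sigma$ of its flow close to $\Gamma_0$, and a smooth positive density $dx$ on $\Sigma$. Parametrize the flow lines by volume. After multiplying $dx$ by a constant, we obtain coordinates $(x,y)\in\Sigma\times[-1,1]$ in which the wall is $\partial\Sigma\times[-1,1]$, Lebesgue measure is $dx\,dy$, and $\Gamma_0$ is a graph $y=\eta_0(x)$ with $|\eta_0|<1/4$.

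Let $\Omega$ be the fluid domain with free surface $\Sigma=\{y=0\}$, and let $Q=\Sigma\times(-1,0)\subset\Omega$. Fix a smooth $\theta(y)$ with $\theta(0)=1$, $\theta=0$ near $-1$, and $|\theta'|\le2$. For $|\eta|<1/4$, the map
$$\Theta_\eta(x,y)=(x,y+\theta(y)\eta(x)),$$
extended by the identity, sends $\Omega$ onto the fluid domain with surface $y=\eta$. Our unknown is $U=(\eta,\varphi)$, where $\varphi=\Phi\circ\Theta_\eta$. In $Q$ put
$$
N=1+\theta'\eta,\qquad B=\frac{\theta\varphi_y}{N},\qquad
\nabla^\eta\chi=\Big(\nabla_x\chi-\frac{\theta\chi_y}{N}\nabla\eta,\ \frac{\chi_y}{N}\Big).
$$

If $n=3$, choose coordinates $(\alpha,r)$ on a collar of $\partial\Sigma=\{r=0\}$, with $\alpha$ periodic and $dx=d\alpha\,dr$. Set
$$T=\vartheta(r)\theta_1(y)\,\partial_\alpha .$$
Here $\vartheta$ is a cutoff supported in the collar with $\vartheta(0)=1$, while $\theta_1=1$ on $\operatorname{supp}\theta$ and $\theta_1=0$ near $-1$. The field $T$ acts on functions on $\Sigma$ and on $\Omega$. **If $n=2$, set $T=0$.** Gradients on $\Sigma$ and $\Omega$ refer to a fixed smooth metric that is a product on $Q$ and Euclidean in the collar coordinates.

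### The weak equation

Take $p=2$ if $n=2$, and $2<p\le3$ if $n=3$. Define
$$
X_q=W^{1,q}(\Sigma)\times W^{1,q}(\Omega),\qquad Y_q=W^{2,q}(\Sigma)\times W^{2,q}(\Omega),
$$
and let $X=X_2$ and $\mathcal O=\{U\in Y_p:\|\eta\|_\infty<1/4\}$. The embedding $Y_2\subset X_p$ is compact. We always write $W=(w,\chi)$ and $Z=(\zeta,\gamma)$.

The total energy is the sum of the kinetic energy, the gravitational energy, $\sigma|\Gamma|$, and $-\sigma\cos\omega_s$ times the wetted area. Up to a constant it has the form
$$
H(U)=\int_\Sigma\ell(x,\eta,\nabla\eta)+\frac12\int_\Omega A\nabla\varphi\cdot\nabla\varphi .
$$
The wetted area has been written as an integral over $\Sigma$ by the divergence theorem; its integrand is affine in $\nabla\eta$. Thus $\ell$ is smooth, and its Hessian $a$ with respect to $\nabla\eta$ is positive definite. In $Q$,
$$A\nabla\varphi\cdot\nabla\varphi=NG\nabla^\eta\varphi\cdot\nabla^\eta\varphi,$$
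where $G$ is the inverse Euclidean metric at $\Theta_\eta(x,y)$. So $A=A(x,y,\eta,\nabla\eta)$ is smooth, symmetric and positive definite. It is independent of $\eta$ outside $\Sigma\times\operatorname{supp}\theta$.

Let $e_1(\alpha,y)\,d\alpha\,dy$ be the area element of the wall, and $e_2(\alpha,\eta,T\eta)\,d\alpha$ the length element of the contact line. For $n=2$, $d\alpha$ is counting measure and $e_2=1$. Then $V_c=e_1\eta_t/e_2$. Extend $b=e_1^2/e_2$ to a smooth positive function $b(x,\eta,T\eta)$ for $x\in\Sigma$. Write $b_2,b_3$ for its derivatives in the last two arguments, with $b_3=0$ if $n=2$. Define
$$
\langle JW,Z\rangle=\int_\Sigma(\chi\zeta-w\gamma),\qquad
\langle\mathcal J(\eta)W,Z\rangle=\langle JW,Z\rangle+\beta\int_{\partial\Sigma}b\,w\zeta,
$$
$$
E(U,W)=\mathcal J(\eta)W+H'(U)\in X^* .
$$

For Lipschitz curves $U$ in $\mathcal O$, system (WW) is equivalent to
$$E(U,U_t)=0.\tag{1}$$
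Indeed, testing with $Z=(0,\gamma)$ gives Laplace's equation, the wall condition and the kinematic condition. The variation $Z=(\zeta,B\zeta)$ moves the surface while keeping $\Phi$ fixed, so it changes the kinetic energy by $\frac12\int_\Sigma|u|^2\zeta$. This is clear for smooth $U$, and extends to $\mathcal O$ by density and Lemma 2 below. With the first variation of area, this test gives
$$
\int_\Sigma(\sigma\kappa-P)\zeta+\int_{\partial\Sigma}\big(\beta V_c+\sigma\cos\omega-\sigma\cos\omega_s\big)e_1\zeta=0 .
$$
These are the two remaining conditions, and the two kinds of test functions span $X$.

### The theorem

Let $E_j(U_0,\dots,U_{j+1})$ be the formal $j$-th time derivative of $E(U,U_t)$, with $\partial_t^iU$ replaced by $U_i=(\eta_i,\varphi_i)$. Fix an integer $k\ge n$. For $\mathbf U=(U_0,\dots,U_k)$ put
$$
\|\mathbf U\|_k=\sum_{j\le k-2}\|U_j\|_{Y_p}+\|U_{k-1}\|_{Y_2}+\|U_k\|_X .
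$$
Call $\mathbf U$ **admissible** if $U_0\in\mathcal O$, $\|\mathbf U\|_k+\|TU_0\|_{Y_p}<\infty$, and the compatibility conditions $E_0=\dots=E_{k-1}=0$ hold.

For a curve $U$, write $\mathbf U(t)=(\partial_t^jU(t))_{j\le k}$. Let $\mathcal S^k$ be the class of curves $U:[0,t_*]\to\mathcal O$ with
$$\operatorname*{ess\,sup}_t\big(\|\mathbf U(t)\|_k+\|TU(t)\|_{Y_p}\big)<\infty .$$
For $n=k=2$ this says only that $U,U_t\in L^\infty(H^2\times H^2)$ and $U_{tt}\in L^\infty(H^1\times H^1)$.

**Theorem 1.** *Let $n\in\{2,3\}$, $k\ge n$, $\sigma>0$ and $\beta\ge0$. Let $\mathbf U^*$ be admissible, with arbitrary contact angles in $(0,\pi)$. If $n=3$, decrease $p$ to a suitable exponent greater than $2$, depending on $\mathbf U^*$. For every $K$ there are $\delta,t_*,C>0$ with the following properties.*

*(i) Existence. Every admissible $\mathbf U$ satisfying*
$$\|\mathbf U\|_k\le K,\qquad \|U_0-U_0^*\|_{Y_p}+\|U_1-U_1^*\|_{X_p}<\delta$$
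*generates a solution $U\in\mathcal S^k$ of (WW) on $[0,t_*]$, of norm at most $C$, with $\partial_t^jU(0)=U_j$ for $j<k$.*

*(ii) Uniqueness. Two solutions in $\mathcal S^n$ with the same value $U(0)$ coincide.*

*(iii) Continuous dependence. Any two solutions from (i) satisfy*
$$\sup_t\|U-\tilde U\|_X\le C\|U_0-\tilde U_0\|_X .$$
*As $\tilde U_0\to U_0$ in $X$ within this family, $\partial_t^j\tilde U\to\partial_t^jU$ in $L^\infty X$ for $j\le k-1$, and in $L^\infty Y_p$ for $j\le k-2$.*

*(iv) Necessity and persistence. If $U\in\mathcal S^k$ is a solution, then for every $t$ the state $U(t)$ is the first entry of an admissible tuple.*

Thus admissibility is necessary and sufficient for local solvability in this class. Section 7 shows that it covers the data of [MW3], and that nontrivial admissible data exist for every $\omega_s\in(0,\pi)$.

## 3. Products and translations

Put $\mathsf dW=(w,\nabla w,\nabla\chi)$. Such objects are pairs $(f,\Xi)$, with $f=(w,\nabla w)$ defined on $\Sigma$ and $\Xi$ on $\Omega$. Let $\mathbb L$ and $\mathbb W_q$ be the spaces of pairs $(f,\Xi)$ of class $L^2$ and $W^{1,q}$ respectively. Then $\langle H'(U),Z\rangle=(\mathbb F(\mathsf dU),\mathsf dZ)_{\mathbb L}$, where
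$$
\mathbb F(f,\Xi)=\Big(\ell_f+\tfrac12\int_{-1}^0A_f\,\Xi\cdot\Xi\,dy,\ \ A\Xi\Big).
$$

**Lemma 2.** *Let $p'\le q\le p$, where $p'$ is the conjugate exponent. On the set $|\eta|<1/4$, the map $\mathbb F$ is smooth from $\mathbb W_p$ to $\mathbb W_p$. Uniformly on bounded sets, its $l$-th derivative is bounded as a map*

*(a) $\mathbb W_q\times\mathbb W_p^{l-1}\to\mathbb W_q$;*

*(b) $\mathbb L\times\mathbb W_p^{l-1}\to\mathbb L$;*

*(c) $\mathbb W_2\times\mathbb W_2\times\mathbb W_p^{l-2}\to\mathbb L$, for $l\ge2$.*

*Proof.* Since $p>\dim\Sigma$, the space $W^{1,p}(\Sigma)$ is an algebra of continuous functions, on which composition with a smooth function is a smooth map. The Hölder and Sobolev inequalities give
$$\|f\tilde f\|_{L^q(\Sigma)}\lesssim\|f\|_{W^{1,q}(\Sigma)}\|\tilde f\|_{L^p(\Sigma)}.\tag{2}$$
Hence $W^{1,p}(\Sigma)$ multiplies $W^{1,q}(\Sigma)$. Applying these facts on each slice $y=\text{const}$ gives
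$$
\|f\Xi\|_{W^{1,q}(Q)}\lesssim\min\big(\|f\|_{W^{1,q}}\|\Xi\|_{W^{1,p}},\ \|f\|_{W^{1,p}}\|\Xi\|_{W^{1,q}}\big),
$$
$$
\Big\|\int_{-1}^0\Xi\,\tilde\Xi\,dy\Big\|_{W^{1,q}(\Sigma)}\lesssim\|\Xi\|_{W^{1,q}(Q)}\|\tilde\Xi\|_{W^{1,p}(Q)} .\tag{3}
$$
The last inequality uses Hölder's inequality in $y$ and $q\ge p'$. Since $\mathbb F$ is polynomial in $\Xi$, smoothness and (a) follow. For (b), use $W^{1,p}(Q)\subset L^2_yL^\infty_x$. For (c), use also $H^1(\Sigma)\subset L^4$ and $H^1(Q)\subset L^2_yL^4_x$. ∎

Let $\mathcal R_q$ be the space of functionals
$$
Z\mapsto\int_\Sigma(f_0\zeta+f_1\cdot\nabla\zeta)+\int_\Omega(F_0\gamma+F_1\cdot\nabla\gamma),
$$
with $f_0,F_0\in L^q$ and $f_1,F_1\in W^{1,q}$, equipped with the quotient norm. Green's formula and the trace theorem identify it with
$$
L^q(\Sigma)\times W^{1-1/q,q}(\partial\Sigma)\times L^q(\Omega)\times W^{1-1/q,q}(\Sigma)\times W^{1-1/q,q}(\partial\Omega\setminus\Sigma).\tag{4}
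$$
There is no condition at the edge, because the two normal traces of $F_1$ involve independent components. The map $H':\mathcal O\to\mathcal R_p$ is smooth, and $\mathcal J(\eta):X_q\to\mathcal R_q$ is bounded.

Let $\tau_s$ denote composition with the flow of $T$. This flow preserves the measures on $\Omega$, $\Sigma$ and $\partial\Sigma$. We let $\tau_s$ act componentwise on $\mathbb L$, and by duality on functionals. For $0<h\le1$ set
$$D_h=\frac{\tau_h-\tau_{-h}}{2h}=\frac1{2h}\int_{-h}^h\tau_sT\,ds,\qquad D_0=T .$$
These operators are skew-symmetric and commute with $\tau_s$. Uniformly in $h$, we have $\|D_hf\|\lesssim\|Tf\|$ and $\|D_hf\|\lesssim h^{-1}\|f\|$ in each Sobolev norm. Also
$$
\|[\nabla,D_h]f\|_{L^2}\lesssim\|\nabla f\|_{L^2},\qquad \|[D_h,c]f\|_{L^2}\le\|Tc\|_\infty\|f\|_{L^2}.\tag{5}
$$

Define $\mathcal J_h$, $E^h$ and $E^h_j$ by replacing $T\eta$ with $D_h\eta$ in $b$. The derivative of $E^h(U,U_1)$ in $U$ is $\mathcal A_h(U,\eta_1)$, where
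$$
\langle\mathcal A_h(U,v)W,Z\rangle=\langle H''(U)W,Z\rangle+\beta\int_{\partial\Sigma}v\,(b_2w+b_3D_hw)\zeta .
$$
For $j\ge1$, the chain rule gives
$$
\langle E_j^h,Z\rangle=\langle\mathcal A_h(U_0,\eta_1)U_j+\mathcal J_h(\eta_0)U_{j+1},Z\rangle+(\rho_j,\mathsf dZ)+\beta\int_{\partial\Sigma}r_j\zeta .\tag{6}
$$
The remainders have the following form.

- $\rho_j$ is a linear combination of terms $\mathbb F^{(l)}(\mathsf dU_0)[\mathsf dU_{i_1},\dots,\mathsf dU_{i_l}]$, with $l\ge2$ and positive indices summing to $j$.
- $r_j$ is a polynomial in $\eta_1,\dots,\eta_j,D_h\eta_1,\dots,D_h\eta_{j-1}$, whose coefficients are smooth functions of $(x,\eta_0,D_h\eta_0)$.

In particular, the last two terms of (6) are bounded in $\mathcal R_p$ in terms of $\|U_i\|_{Y_p}$ for $i<j$ and $\|U_j\|_{X_p}$.

Wherever $A$ depends on $\eta$, the flow translates $\eta$ and $\varphi$ by the same map, since $\theta_1=1$ there. Conjugation by $\tau_s$ therefore only replaces $\ell,A,b$ by coefficients depending smoothly on $s$. On bounded subsets of $Y_p$, uniformly in $h$, it follows that
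$$
\begin{aligned}
\tau_sE_j^h(\mathbf U)&=E_j^h(\tau_s\mathbf U)+O(s)&&\text{in }\mathcal R_p,\\
\tau_s\mathcal A_h(U,v)\tau_{-s}&=\mathcal A_h(\tau_sU,\tau_sv)+O(s)&&\text{in }\mathcal L(Y_p,\mathcal R_p),\\
\tau_s\mathbb F'(\mathsf dU)\tau_{-s}&=\mathbb F'(\mathsf d\tau_sU)+O(s)&&\text{in }\mathcal L(\mathbb L).
\end{aligned}\tag{7}
$$
By reflexivity, $TU\in Y_p$ if and only if $\|\tau_sU-U\|_{Y_p}=O(s)$. For functionals we put
$$\|F\|_\sharp=\|F\|_{\mathcal R_p}+\sup_{0<|s|\le1}|s|^{-1}\|\tau_sF-F\|_{\mathcal R_p}.$$

## 4. The linearized operator

We often use Ehrling's inequality: a compact operator on a reflexive space is bounded by an arbitrarily small multiple of the norm plus a multiple of any weaker norm.

**Lemma 3.** *Let $U\in\mathcal O$ and $\chi\in H^1(\Omega)$. If the functional $F:\gamma\mapsto\int_\Omega A\nabla\chi\cdot\nabla\gamma$ lies in $\mathcal R_2$, then*
$$\|\chi\|_{H^2}\lesssim\|F\|_{\mathcal R_2}+\|\chi\|_{H^1}.$$
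*The same holds on $\Sigma$ for the form $\int_\Sigma a\nabla w\cdot\nabla\zeta$.*

*Proof.* We use [ABDG, Theorem 2.17]. On a bounded convex domain in $\mathbb R^3$, an $L^2$ vector field with divergence and curl in $L^2$ and zero normal trace belongs to $H^1$, with the corresponding estimate. Lower dimensions follow by adding dummy variables.

First consider a constant matrix $A$ on a cube. A linear change of variables makes $A$ the identity and leaves the domain convex. The cited theorem applies to $\nabla\chi-F_1$ and gives $\chi\in H^2$. Thus the form $\int(A\nabla\chi\cdot\nabla\gamma+\chi\gamma)$ defines isomorphisms $H^1\to(H^1)^*$ and $H^2\to\mathcal R_2$ on the cube.

Near any point $o\in\overline\Omega$, including an edge point, smooth coordinates identify $\Omega$ with part of a cube. Let $\psi$ be a cutoff at scale $R$ around $o$, and put $\tilde A=A(o)+\psi(A-A(o))$. By Morrey's inequality, the oscillation of $A$ on $\operatorname{supp}\psi$ is $o(R^{1-(n-1)/p})$. Hence
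$$\|\tilde A-A(o)\|_\infty+\sup_y\|\nabla\tilde A(\cdot,y)\|_{L^p}\to0\qquad(R\to0).$$
By (2), $\tilde A-A(o)$ is then a small multiplier on both $L^2$ and $H^1$. So both isomorphisms persist for $\tilde A$.

Multiply $\chi$ by a smooth cutoff supported where $\psi=1$. The product solves the $\tilde A$-problem, with data bounded in $\mathcal R_2$ by $C(\|F\|_{\mathcal R_2}+\|\chi\|_{H^1})$. A finite covering completes the proof. The proof on $\Sigma$ is the same. ∎

Next we compute the Hessian. Put $\xi(W)=\nabla^\eta\chi-B(\nabla w,0)$, and let $V\in W^{1,p}(Q)$ be $\theta$ times the $x$-component of $G\nabla^\eta\varphi$. Differentiating twice in $(\nabla\eta,\nabla\varphi)$ gives
$$
\begin{aligned}
\langle H''(U)W,Z\rangle={}&\int_\Sigma a\nabla w\cdot\nabla\zeta+\int_\Omega NG\,\xi(W)\cdot\xi(Z)\\
&-\int_QV\cdot(\chi_y\nabla\zeta+\gamma_y\nabla w)+\langle\mathcal KW,Z\rangle .
\end{aligned}\tag{8}
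$$
Outside $Q$, the second integrand means $A\nabla\chi\cdot\nabla\gamma$. The operator $\mathcal K$ collects the terms in which $w$ or $\zeta$ is undifferentiated.

The operator $\mathcal K$ is compact from $X$ to $X^*$, and from $Y_2$ to $\mathcal R_2$. Indeed, by Lemma 2, the terms with undifferentiated $w$ depend boundedly on $w\in L^2$, respectively $w\in H^1$. The others have the form $\int_\Sigma f\zeta$, with $f$ bounded in $L^2$, respectively $H^1$.

The key fact about the transport term is that
$$
\chi\mapsto\int_{-1}^0V\chi_y\,dy\quad\text{is compact }H^1(\Omega)\to L^2(\Sigma)\text{ and }H^2(\Omega)\to H^1(\Sigma).\tag{9}
$$
For smooth $V$, integrate by parts in $y$ and use compactness of traces. The general case follows by density, since both operator norms are at most $C\|V\|_{W^{1,p}}$ by the proof of Lemma 2.

Let $X^\circ=\{Z\in X:\zeta|_{\partial\Sigma}=0\}$, and define the seminorm $|W|=\|JW\|_{(X^\circ)^*}$. It vanishes exactly when $w=0$ and $\chi|_\Sigma=0$.

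**Lemma 4.** *Locally uniformly in $U\in\mathcal O$, there are $c_1,C>0$ such that*
$$\langle H''(U)W,W\rangle\ge c_1\|W\|_X^2-C|W|^2 .$$
*Also, $\|\chi\|_{L^2(\Sigma)}\le\delta'\|W\|_X+C_{\delta'}|W|$ for every $\delta'>0$.*

*Proof.* Since $B\in L^2_yL^\infty_x$, we have $\|\nabla\chi\|_{L^2}\lesssim\|\xi(W)\|_{L^2}+\|\nabla w\|_{L^2}$. By (8) and (9), $H''(U)$ is therefore the sum of a coercive form and a compact form on $X$.

If the first inequality failed at $U$, there would be unit vectors $W^m\rightharpoonup W$ with $|W^m|\to0$ and $\limsup\langle H''W^m,W^m\rangle\le0$. Then $w=0$ and $\chi|_\Sigma=0$. Weak lower semicontinuity gives $\int A\nabla\chi\cdot\nabla\chi\le0$, so $W=0$. The compact part then tends to zero, which contradicts coercivity of the other part. Local uniformity follows from Lemma 2(b).

The second inequality is Ehrling's inequality for $H^{1/2}(\Sigma)\subset L^2(\Sigma)\subset H^{-1}(\Sigma)$. ∎

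Let $\lambda$ also denote $\lambda$ times the $L^2(\Sigma)\times L^2(\Omega)$ pairing. Freeze the operator at the given data:
$$L_h=\mathcal A_h(U_0^*,\eta_1^*)+\lambda .$$

**Lemma 5.** *Take $\lambda$ large and, if $n=3$, decrease $p>2$ suitably. Then $L_h$ is bounded and coercive on $X$, and is an isomorphism $Y_q\to\mathcal R_q$ for $q\in\{2,p\}$. All bounds are uniform in $0\le h\le1$.*

*Proof.* **Coercivity.** The coefficient $c_0=\beta\eta_1^*b_3(x,\eta_0^*,D_h\eta_0^*)$ is bounded in $W^{2,p}$, because $TU_0^*\in Y_p$. The form $\int_{\partial\Sigma}c_0D_hw\,\zeta$ is bounded on $H^1(\Sigma)$, by the duality of $H^{\pm1/2}(\partial\Sigma)$. By skew-symmetry and (5),
$$\Big|\int_{\partial\Sigma}c_0D_hw\;w\Big|\lesssim\|w\|_{L^2(\partial\Sigma)}^2 .\tag{10}$$
Since $H''$ is coercive plus compact, Ehrling's inequality gives coercivity for large $\lambda$.

**The surface operator.** Let $\langle\mathcal P_hw,\zeta\rangle=\int_\Sigma a\nabla w\cdot\nabla\zeta+\int_{\partial\Sigma}c_0D_hw\,\zeta$. For smooth $w$, test with $\zeta=-T^2w$ and integrate by parts in $T$. Applying (10) to $Tw$, we get
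$$
\|Tw\|_{H^1}^2\lesssim\big(\|\mathcal P_hw\|_{\mathcal R_2}+\|(1+|\nabla a|)\nabla w\|_{L^2}\big)\|Tw\|_{H^1}+\|Tw\|^2_{L^2(\partial\Sigma)} .
$$
Lemma 3 gives $\|w\|_{H^2}\lesssim\|\mathcal P_hw\|_{\mathcal R_2}+\|Tw\|_{H^1}+\|w\|_{H^1}$. The maps $w\mapsto|\nabla a|\nabla w$ and $w\mapsto Tw|_{\partial\Sigma}$ are compact from $H^2$ to $L^2$. For the first, approximate $\nabla a$ in $L^p$ by bounded functions and use (2). Hence
$$\|w\|_{H^2}\lesssim\|\mathcal P_hw\|_{\mathcal R_2}+\|w\|_{H^1},\tag{11}$$
and by density this holds on $H^2$. It also holds with $c_0$ replaced by $sc_0$, $0\le s\le1$. By homotopy and Lemma 3, $\mathcal P_h$ is Fredholm of index zero.

**The coupled operator for $q=2$.** Let $\Lambda Z=(\zeta,\gamma+B\zeta)$. By (2) and (3), $F\mapsto F\circ\Lambda$ is an automorphism of $\mathcal R_2$; its inverse is obtained by changing the sign of $B$. We have the cancellation
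$$\xi(\Lambda Z)=\nabla^\eta\gamma+\zeta\nabla^\eta B .$$
Substitution in (8) gives
$$
\langle L_hW,\Lambda Z\rangle=\langle\mathcal P_hw,\zeta\rangle+\int_\Omega\big(A\nabla\chi+F[w]\big)\cdot\nabla\gamma+\langle\mathcal K_hW,Z\rangle ,
$$
where $F[w]$ is linear in $\nabla w$ and $\|F[w]\|_{H^1}\lesssim\|w\|_{H^2}$. The remainder $\mathcal K_h$ consists of $\langle\mathcal KW,\Lambda Z\rangle$, the terms containing $\lambda$ and $b_2$, and
$$
-\int_Q\chi_yV\cdot\nabla\zeta+\int_Q\zeta\,\big(NG\xi(W)\cdot\nabla^\eta B-B_yV\cdot\nabla w\big).
$$
All these terms are compact from $Y_2$ to $\mathcal R_2$. For the first integral this is (9). In the second, $\nabla B\in L^p(Q)$ multiplies expressions that are bounded in $H^1(Q)$ by $C\|W\|_{Y_2}$; approximate $\nabla B$ by bounded functions and use (2). Only the $b_2$ term depends on $h$, and its $\mathcal R_2$ norm is at most $C\|W\|_X$.

The principal part is triangular. Lemma 3, (11) and Ehrling's inequality show that $L_h$ has index zero and that
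$$\|W\|_{Y_2}\lesssim\|L_hW\|_{\mathcal R_2}+\|W\|_X .$$
Coercivity removes the last term. Thus $L_h$ is uniformly invertible.

**The case $q=p>2$.** We use Shneiberg's theorem [S], in the quantitative form [Eg, Theorem 1.3.25]. If an operator is bounded between two complex interpolation scales and invertible at one interior parameter, it is invertible at nearby parameters. The size of the neighbourhood and the bounds on the inverses depend only on the given bounds.

The spaces $Y_q$ and (4), for $p'\le q\le p$, are such scales. The operators $L_h$ are uniformly bounded on them by Lemma 2(a). Hence they are uniformly invertible for some $q>2$, which we rename $p$. ∎

This fixes $p$. Let $\mathcal N$ be the set of $(U,v)$ with $\|U-U_0^*\|_{Y_p}<3\delta$ and $\|v-\eta_1^*\|_{W^{1,p}}<3\delta$. Choose $\delta$ so small that on $\mathcal N$ we have $U\in\mathcal O$, Lemma 4 holds uniformly, and
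$$
\|L_h^{-1}(\mathcal A_h(U,v)+\lambda)-I\|_{\mathcal L(Y_q)}\le\tfrac12,\qquad q\in\{2,p\},\quad 0\le h\le1.\tag{12}
$$

**Lemma 6.** *Let $0\le\varepsilon\le1$, and take suprema over an interval $[0,t_1]$. If $\varepsilon=0$, the terms at time $0$ below are omitted and no time regularity is needed.*

*(a) Let $q\in\{2,p\}$. Let $W\in C^1Y_q$ solve $\varepsilon L_hW_t+\bar{\mathcal A}W=F$, where each $\bar{\mathcal A}(t)$ is an average of operators $\mathcal A_h(U,v)$ with $(U,v)\in\mathcal N$. Then*
$$\sup\|W\|_{Y_q}\le2\|W(0)\|_{Y_q}+C\sup\big(\|F\|_{\mathcal R_q}+\|W\|_{X_q}\big).$$

*(b) Let $U,U_1\in C^0Y_p$ satisfy $(U,\eta_1)\in\mathcal N$ and $\varepsilon L_hU_1+E^h(U,U_1)=F$. If $\varepsilon>0$, assume $U_1=U_t$. Then $\sup\|TU\|_{Y_p}$ is bounded in terms of $\|TU(0)\|_{Y_p}$, $\sup\|U_1\|_{Y_p}$ and $\sup\|F\|_\sharp$.*

*Proof.* (a) The equation reads
$$(1+\varepsilon\partial_t)W=\big(I-L_h^{-1}(\bar{\mathcal A}+\lambda)\big)W+L_h^{-1}(F+\lambda W).$$
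The kernel $\varepsilon^{-1}e^{-t/\varepsilon}$ has integral one on $(0,\infty)$. So $\sup\|W\|_{Y_q}$ is at most $\|W(0)\|_{Y_q}$ plus the supremum of the norm of the right side. Now use (12).

(b) By (7) and the regularity of $U_0^*$ and $\eta_1^*$, we have $\tau_sL_h\tau_{-s}=L_h+O(s)$. Also $\|\tau_sU_1-U_1\|_{X_p}\lesssim|s|\,\|U_1\|_{Y_p}$. Apply $\tau_s-1$ to the equation and use (7). For small $s$, the difference $W=\tau_sU-U$ satisfies $\varepsilon L_hW_t+\bar{\mathcal A}W=O(s)$ in $\mathcal R_p$, with $\bar{\mathcal A}$ as in (a). Since $\|W\|_{X_p}=O(s)$, we apply (a), divide by $|s|$, and let $s\to0$. ∎

## 5. The energy inequality

**Lemma 7.** *Let $0\le h\le1$ and $\varepsilon=h^2$. Suppose $W\in W^{1,\infty}(0,t_1;Y_2)$ satisfies, for all $Z\in X$,*
$$
\langle(\varepsilon L_h+J)W_t,Z\rangle+(\mathbb A\mathsf dW+\rho,\mathsf dZ)+\beta\int_{\partial\Sigma}\big(b(w_t+cD_hw)+f\big)\zeta=0 .\tag{13}
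$$
*Here $b>0$, and $\mathbb A$ is $\mathbb F'(\mathsf dU)$ or an average of such operators. Assume*
$$
\|U\|_{Y_p}+\|U_t\|_{Y_p}+\|TU\|_{Y_p}+\|b\|_\infty+\|1/b\|_\infty+\|c\|_{W^{2,p}(\Sigma)}+\|c_t\|_{W^{1,p}(\Sigma)}\le M_1 .
$$
*Put $S=\frac12(cD_h+D_hc)$ and*
$$\mathcal E=\tfrac12(\mathbb A\mathsf dW,\mathsf dW)+(\rho,\mathsf dW)+\int_\Sigma\chi\,Sw .$$
*Then, uniformly in $h$,*
$$
\mathcal E'\le C(M_1)\big(\|W\|_X^2+\|\rho\|_{\mathbb W_2}^2+\|\rho_t\|_{\mathbb L}^2+\|f\|_{L^2(\partial\Sigma)}^2\big).
$$

*Proof.* Regard $c$ as a function on $Q$ independent of $y$. Since $T$ vanishes near $y=-1$ and outside $Q$, the operator $S$ is defined on $\Omega$, $\Sigma$ and $\partial\Sigma$. It is skew-symmetric and commutes with traces. We need three bounds:
$$\|Sw\|_{L^2(\Sigma)}\lesssim\|c\|_{W^{1,p}}\|w\|_{H^1},\tag{14}$$
$$\|\mathsf dSW-S\mathsf dW\|_{\mathbb L}\lesssim\|W\|_X,\qquad\|[\mathbb A,S]\|_{\mathcal L(\mathbb L)}\lesssim1 .\tag{15}$$
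The first follows from (2). For the second, write
$$2[\nabla,S]\chi=\nabla c\,D_h\chi+D_h(\chi\nabla c)+c[\nabla,D_h]\chi+[\nabla,D_h](c\chi),$$
and likewise for $w$. Then use (5) and the fact that $\nabla c\in W^{1,p}$ multiplies $H^1$. For the third, $\mathbb A$ commutes with multiplication by $c$. Moreover, $[\mathbb A,D_h]$ is bounded, by (7), Lemma 2(b) and the bound on $TU$.

Test (13) with $Z=W_t+SW$, and consider the terms in turn.

*Regularization.* We have $\|SW\|_X\lesssim h^{-1}\|W\|_X$ for $h>0$. Since $\varepsilon=h^2$, coercivity and Young's inequality give
$$\varepsilon\langle L_hW_t,W_t+SW\rangle\ge-C\|W\|_X^2 .$$

*The term $J$.* Skew-symmetry of $J$ and $S$ gives
$$
\langle JW_t,Z\rangle=\int_\Sigma(\chi_tSw+\chi Sw_t)=\frac d{dt}\int_\Sigma\chi Sw-\int_\Sigma\chi S_tw .
$$
The last integral is $O(\|W\|_X^2)$, by (14) applied with $c_t$.

*The Hessian.* The operator $\mathbb A$ is symmetric. Testing with $W_t$ gives the derivative of the first two terms of $\mathcal E$, minus $\frac12(\mathbb A_t\mathsf dW,\mathsf dW)+(\rho_t,\mathsf dW)$. By Lemma 2(b), $\mathbb A_t$ is bounded on $\mathbb L$. By (15), testing with $SW$ gives
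$$
\tfrac12([\mathbb A,S]\mathsf dW,\mathsf dW)-(S\rho,\mathsf dW)+O\big(\|W\|_X^2+\|\rho\|_{\mathbb L}^2\big)=O\big(\|W\|_X^2+\|\rho\|_{\mathbb W_2}^2\big).
$$

*Friction.* With $\zeta=w_t+Sw$ we have $w_t+cD_hw=\zeta-\frac12[D_h,c]w$. The boundary term is therefore
$$
\beta\int_{\partial\Sigma}\big(b\zeta+f-\tfrac12b[D_h,c]w\big)\zeta\ge-C\big(\|f\|^2_{L^2(\partial\Sigma)}+\|W\|_X^2\big).
$$
Adding the four contributions proves the lemma. ∎

## 6. Proof of Theorem 1

### Approximation of the data

**Lemma 8.** *Let $\mathbf U$ be as in Theorem 1(i). There are $\mathbf U^m\in Y_p^{k+1}$, with $TU_j^m\in Y_p$ for all $j\le k$, such that*
$$\|\mathbf U^m-\mathbf U\|_k\to0,\qquad\|E_j(\mathbf U^m)\|_\sharp\to0\quad(j<k),\qquad\|TU_0^m\|_{Y_p}\le C(K).$$

*Proof.* Choose smooth $U_k^m\to U_k$ in $X$. If $n=2$, leave the other entries unchanged.

Let $n=3$, so $k\ge3$. Write $\mathbf U'=(U_0,\dots,U_{k-1})$. By (6) and Lemma 2, the map $\mathbf E=(E_0,\dots,E_{k-1})$ is smooth near $\mathbf U$, from $Y_p^{k-1}\times Y_2\times X$ to $\mathcal R_p^{k-1}\times\mathcal R_2$. Up to compact operators, $\partial_{\mathbf U'}\mathbf E$ is triangular with diagonal entries $\mathcal A_0(U_0,\eta_1)+\lambda$. By (12), it is Fredholm of index zero. For the same reason it is Fredholm from $Y_p^k$ to $\mathcal R_p^k$ at points of $Y_p^{k+1}$ with $(U_0,\eta_1)\in\mathcal N$.

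Choose a finite-rank operator $\Pi$ such that $\partial_{\mathbf U'}\mathbf E(\mathbf U)+\Pi$ is invertible. By density, its range may be taken to consist of functionals with smooth coefficients. The implicit function theorem gives $\mathbf U'^m\to\mathbf U'$ with
$$\mathbf E(\mathbf U'^m,U_k^m)=-\Pi(\mathbf U'^m-\mathbf U').$$
The right side tends to zero in a finite-dimensional space of smooth functionals, and hence in $\|\cdot\|_\sharp$. The last component of this equation and (6) give $(\mathcal A_0(U_0^m,\eta_1^m)+\lambda)U^m_{k-1}\in\mathcal R_p$. By (12), $U_{k-1}^m\in Y_p$.

Fix $m$ and put $\mathbf W_s=\tau_s\mathbf U'^m-\mathbf U'^m$. This tends to zero in $Y_p^k$ and is $O(s)$ in $X_p^k$. By (7) and the smoothness of $U_k^m$ and of the residual,
$$\mathbf E(\mathbf U'^m+\mathbf W_s,U_k^m)-\mathbf E(\mathbf U'^m,U_k^m)=O(s)\quad\text{in }\mathcal R_p^k .$$
The Fredholm property now gives
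$$
\|\mathbf W_s\|_{Y_p^k}\lesssim\|\partial_{\mathbf U'}\mathbf E\,\mathbf W_s\|_{\mathcal R_p^k}+\|\mathbf W_s\|_{X_p^k}\le O(s)+o\big(\|\mathbf W_s\|_{Y_p^k}\big).
$$
Thus $TU_j^m\in Y_p$ for every $j$. The uniform bound on $TU_0^m$ is Lemma 6(b) with $\varepsilon=0$. ∎

### The regularized problem

For each $m$, take $h>0$ and $\varepsilon=h^2$, and consider
$$\varepsilon L_hU_t+E^h(U,U_t)=F(t),\qquad U(0)=U_0^m,\tag{16}$$
where
$$F(t)=\sum_{j<k}\frac{t^j}{j!}\big(\varepsilon L_hU_{j+1}^m+E_j^h(\mathbf U^m)\big).$$

For fixed $m$, the norms $\|L_hU_{j+1}^m\|_\sharp$ are bounded as $h\to0$, by (7). Also $D_h\eta_i^m\to T\eta_i^m$ in $W^{2,p}$, so $E_j^h(\mathbf U^m)\to E_j(\mathbf U^m)$ in $\|\cdot\|_\sharp$. We can therefore choose $h=h_m\to0$ so that all coefficients of $F$ tend to zero in $\|\cdot\|_\sharp$.

The operator $\varepsilon L_h+\mathcal J_h(\eta):Y_p\to\mathcal R_p$ is a compact perturbation of an isomorphism. It is injective, because $L_h$ is coercive and $\langle\mathcal J_hW,W\rangle\ge0$. Hence it is invertible, and (16) is a smooth ordinary differential equation in $\mathcal O$. Its local solution is smooth in time with values in $Y_p$. By the choice of $F$ and induction, $\partial_t^jU(0)=U_j^m$ for $j\le k$.

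### Uniform bounds

Write $U_j=\partial_t^jU$. Suppose that $\|\mathbf U(t)\|_k\le M$ on $[0,t_1]$, where $t_1\le t_*\le1$. Below, $C_0$ denotes constants that depend on $K$ and $\mathbf U^*$ but not on $M$ or $m$. We take $t_*$ small and $m$ large, depending on $M$.

*Step 1: lower derivatives.* We have $\|U(t)-U(0)\|_{Y_p}\le Mt_*$. For $j<k$, the curve $U_j$ is bounded in $Y_2$ and Lipschitz in $X$, with constants $CM$. By Ehrling's inequality, $\|U_j(t)-U_j(0)\|_{X_p}\le\delta$ for small $t_*$. So $U$ and $\eta_t$ stay within $2\delta$ of the centre of $\mathcal N$, and $\|U_j\|_{X_p}\le C_0$ for $j<k$.

Differentiate (16) $j$ times, and use (6) and Lemma 6(a). Induction on $j\le k-2$ with $q=p$, followed by $j=k-1$ with $q=2$, gives
$$
\sum_{j\le k-2}\sup\|U_j\|_{Y_p}\le C_0,\qquad\sup\|U_{k-1}\|_{Y_2}\le C_0\big(1+\sup\|U_k\|_X\big).\tag{17}
$$
Lemma 6(b) gives $\sup\|TU\|_{Y_p}\le C(M)$.

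*Step 2: the top derivative.* Since $\partial_t^kF=0$, formula (6) shows that $W=U_k$ solves (13) with
$$\mathbb A=\mathbb F'(\mathsf dU),\qquad\rho=\rho_k,\qquad c=\eta_tb_3/b,\qquad f=\eta_tb_2w+r_k .$$
We check the quantities in Lemma 7.

- If $n=2$, then $c=0$. If $n=3$, then $\eta$, $D_h\eta$ and $\eta_t$ are bounded in $W^{2,p}$, and their time derivatives are bounded in $W^{1,p}$. Thus $M_1\le C(M)$. Step 1 also gives $\|c\|_{W^{1,p}}\le C_0$.
- The factors $\eta_i$ ($i\le k$) and $D_h\eta_i$ ($i<k$) of $f$ are bounded in $H^1(\Sigma)$. Their traces are bounded in $L^r(\partial\Sigma)$ for every $r<\infty$. So $\|f\|_{L^2(\partial\Sigma)}\le C(M)$.
- In each term of $\rho_k$, all factors but at most one are bounded in $\mathbb W_p$. For $n=2$ this holds because $p=2$, and for $n=3$ because $2(k-1)>k$. Lemma 2(a) gives $\|\rho\|_{\mathbb W_2}\le C(M)$.
- In each term of $\partial_t\rho_k$, the indices are at most $k$ and sum to $k+1$. If one index is $k$, the only other index is $1$, and Lemma 2(b) applies. Otherwise Lemma 2(c) applies, since for $n=3$ at most two indices equal $k-1$. So $\|\rho_t\|_{\mathbb L}\le C(M)$.

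Lemma 7 and integration in time now give
$$\mathcal E(t)\le C_0+t_*C(M),\qquad\|\rho(t)\|_{\mathbb L}\le C_0+t_*C(M).$$
For test functions in $X^\circ$, the friction term in (13) vanishes. Hence $\partial_t(\varepsilon L_h+J)W$ is bounded by $C(M)$ in $(X^\circ)^*$, and
$$|W(t)|\le C_0+(t_*+\varepsilon)C(M).$$
For small $t_*$ and large $m$, all three quantities are at most $C_0$. Lemma 4 and (14) give $\mathcal E\ge\frac{c_1}4\|W\|_X^2-C_0$. Thus $\|U_k\|_X\le C_0$, and (17) yields $\|\mathbf U(t)\|_k\le C_0$.

*Step 3: closing the argument.* Choose $M$ larger than twice this last constant and twice the initial norms. Then choose $t_*$. By continuity, the bound $M$ is never reached before time $t_*$. As $U_t$ is bounded in $Y_p$ and $U$ stays in a closed ball inside $\mathcal O$, the solution of (16) exists on all of $[0,t_*]$.

### Proof of (i)

Denote these solutions by $U^m$. They are bounded in $\mathcal S^k$. By the Arzelà–Ascoli theorem, a subsequence converges in $C^{k-1}([0,t_*];X_p)$. By weak-* compactness, the limit $U$ lies in $\mathcal S^k$ and obeys the same bounds.

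Lemma 2(b) gives $H'(U^m)\to H'(U)$ in $X^*$. The embedding $W^{2,p}(\Sigma)\subset C^1$ is compact, so $D_{h_m}\eta^m\to T\eta$ uniformly. The terms $\varepsilon L_hU_t^m$ and $F$ tend to zero. Thus $U$ solves (1), with the required initial values.

### Proof of (ii) and (iii)

Let $U,\tilde U\in\mathcal S^n$ be solutions. Their difference $W=U-\tilde U$ solves (13) with $\varepsilon=h=0$, $\rho=0$, and
$$
\mathbb A=\int_0^1\mathbb F'(\mathsf d\tilde U+s\,\mathsf dW)\,ds,\qquad b=b(x,\eta,T\eta),\qquad c=\frac{\tilde\eta_t\bar b_3}{b},\qquad f=\tilde\eta_t\bar b_2w .
$$
The bars denote averages along the same segment. The hypotheses of Lemma 7 hold as in Step 2, so $\mathcal E'\lesssim\|W\|_X^2$. Testing with $X^\circ$ gives $|W_t|\lesssim\|W\|_X$.

The segments joining $U(t)$ and $\tilde U(t)$ form a compact subset of $\mathcal O$, so Lemma 4 holds uniformly on them. By that lemma and (14), $\mathcal E+C_1|W|^2$ is comparable to $\|W\|_X^2$ for large $C_1$. Gronwall's inequality gives
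$$\sup_t\|W\|_X\le C\|W(0)\|_X .$$
This proves (ii). For the solutions in (i) the constant is uniform, since they are uniformly bounded and remain in $\mathcal N$.

Now let $\tilde U_0\to U_0$ in $X$ within that family. Interpolation in time with the $W^{k,\infty}X$ bound gives convergence in $C^{k-1}X$. The $Y_2$ bounds improve this to convergence in $C^{k-1}X_p$. Subtract the equations $E_0=0$ for the two solutions. Lemma 6(a) with $\varepsilon=0$ gives convergence in $L^\infty Y_p$.

For $1\le j\le k-2$, use (6) and (12) to solve $E_j=0$ for $U_j\in Y_p$. The result depends on $U_0,\dots,U_{j-1}\in Y_p$ and $U_j,U_{j+1}\in X_p$, and is Lipschitz on bounded sets. Induction on $j$ proves (iii).

### Proof of (iv)

By Lemma 2, equation (1) can be differentiated $k-1$ times. So $\mathbf U(t)$ is admissible, with bounded norm, for almost every $t$. For an arbitrary $t$, choose such times $t_m\to t$. Then $U(t_m)\to U(t)$ in $Y_p$, and the entries of order less than $k$ converge in $X_p$. Along a subsequence, all entries and $TU(t_m)$ converge weakly in their spaces. By Lemma 2(b) we may pass to the limit in $E_0$ and in (6). The limit is an admissible tuple with first entry $U(t)$. ∎

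## 7. The admissible data

### Comparison with Ming and Wang

Let $n=2$. In [MW3, §4.1], finiteness of the lower-order energy is shown to give
$$\Gamma_0\in H^4,\qquad u\in H^2(\Omega_0),\qquad u\cdot\nu\in H^{5/2}(\Gamma_0),\qquad P\in H^{5/2}(\Omega_0).$$
Any such state is admissible for $k=2$, whatever its angles, provided it satisfies the contact law and its first time derivative.

To see this, let $u^x,u^y$ be the components of $u$ in our coordinates. The equations prescribe
$$
\eta_1=u^y-u^x\eta_x\in H^{5/2},\qquad\varphi_1=B\eta_1-\big(P+\tfrac12|u|^2+gz\big)\circ\Theta_\eta\in H^2 .
$$
By Euler's equation, the material derivatives $\dot u^x,\dot u^y$ have traces in $H^1$. Differentiating the kinematic and Bernoulli conditions gives
$$
\eta_2=\dot u^y-\eta_x\dot u^x-2u^x\partial_x\eta_1-(u^x)^2\eta_{xx}\in H^1,
$$
$$
\varphi_2|_\Sigma=\partial_t\big(B\eta_t-\tfrac12|u|^2-gz-\sigma\kappa\big)\in H^{1/2}.
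$$
Any $H^1$ extension of this trace completes an admissible triple.

In [MW3], $V_c$ is written as the fluid velocity at the contact point. For our solutions the two agree. The relation $\sigma\kappa=P$ gives $\eta(t)\in W^{2,3}$. Lemma 3 and Shneiberg's theorem, applied to the Neumann problem as in Lemma 5, then give $\varphi(t)\in W^{2,q}$ for some $q>2$. So $u$ is continuous up to the corners. There the wall condition and the kinematic condition identify it with the velocity of the contact point.

### Nontrivial data for every angle

Smooth equilibria exist for every $g$ and every $\omega_s\in(0,\pi)$. For example, take a horizontal surface in a symmetric vessel whose wall meets it at the angle $\omega_s$.

**Proposition 9.** *Near any smooth equilibrium, and for any $k\ge n$, the admissible tuples form a smooth manifold parametrized by an open subset of $X$. Parameters with different first components give different initial states $U_0$.*

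*Proof.* An equilibrium has the form $U^*(t)=(\eta^*,-P_*t)$ with $P_*$ constant. There the linearization of $E_j$ is $\mathcal JW_{j+1}+H''W_j$, with time-independent operators.

For $q\in\{2,p\}$, the operator $H''+\mu\mathcal J:Y_q\to\mathcal R_q$ is a compact perturbation of $L_0$. An element $W$ of its kernel satisfies $\langle H''W,W\rangle\le0$ and $\mu|W|\lesssim\|W\|_X$. By Lemma 4, $W=0$ if $\mu$ is large. The operator is then invertible.

Put $\hat W_j=\sum_{i\le j}\binom ji(-\mu)^{j-i}W_i$, and form the same combinations of the linearized equations. They become
$$\mathcal J\hat W_{j+1}+(H''+\mu\mathcal J)\hat W_j,\qquad j<k .$$
Given these quantities and $\hat W_k$, we can solve uniquely for $\hat W_{k-1},\dots,\hat W_0$. By the inverse function theorem,
$$\mathbf U\mapsto\Big(E_0,\dots,E_{k-1},\ \sum_{i\le k}\binom ki(-\mu)^{k-i}U_i\Big)$$
is a local diffeomorphism for the norm $\|\cdot\|_k$. Its last component parametrizes the set $E_0=\dots=E_{k-1}=0$. On this set $TU_0\in Y_p$, by Lemma 6(b).

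Finally, $U_0$ determines $U_1,\dots,U_{k-1}$ by Theorem 1. It then determines $\eta_k$ through $E_{k-1}=0$. So it determines the first component of the parameter. ∎
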